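# A Woodin limit of Woodin cardinals from the determinacy of long games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if all open games of length $\omega_1$ with lightface $\Pi^1_1$ payoff are determined, then there is an inner model with a Woodin cardinal that is a limit of Woodin cardinals. In particular, such a model exists if all ordinal definable games of length $\omega_1$ are determined. This proves a conjecture of Müller. The proof uses no fine structure.

## 1. Introduction

Neeman [N1, N2] proved from large cardinals that many long games are determined. Converses are known for the shorter games.

- Aguilera and Müller showed that projective determinacy for games on reals is equivalent to the existence of all $M_n^\sharp(\mathbb R)$ [AM2]. They also obtained $\omega+n$ Woodin cardinals from $\boldsymbol\Pi^1_{n+1}$ games of length $\omega^2$ [AM1].
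- The converses for all fixed countable lengths are due to Trang and Woodin [Tr], Aguilera and Müller, and Aguilera and Gappo; see [GM].
- The strongest such converse is due to Gappo and Müller [GM]. It concerns a game just beyond fixed countable length, and reaches a cardinal $\lambda$ below which the Woodin cardinals have order type $\lambda$. They note that the converses of Neeman's theorems remain open except for fixed countable length.

Much higher up, suppose there is an iterable proper class model with a Woodin limit of Woodin cardinals that is countable in $V$. Neeman and Woodin showed that there is then a model of ZFC in which all games of length $\omega_1$ that are ordinal definable from reals are determined [N1]. Müller [Mü, §3] conjectured that, conversely, this determinacy hypothesis yields a model of ZFC with a Woodin limit of Woodin cardinals. She observed that existing core model methods do not reach this level. We prove the conjecture from a weaker hypothesis.

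In a game of length $\omega_1$ the players alternately play natural numbers, with I moving at even ordinals. The game is *open with payoff* $C\subseteq\omega^{<\omega_1}$ if I wins exactly when some initial segment of the run lies in $C$. The set $C$ is *$\Pi^1_1$ in the codes* if the set of reals coding its members is lightface $\Pi^1_1$. Neeman [N2] proved these games determined from an iterable model with indiscernible Woodin cardinals.

**Theorem 1 (ZFC).** *Suppose that every open game of length $\omega_1$ whose payoff is $\Pi^1_1$ in the codes is determined. Then there is a set of ordinals $X$ such that $L[X]$ satisfies "there is a Woodin cardinal that is a limit of Woodin cardinals."*

**Corollary 2 (Müller's conjecture).** *If all ordinal definable games of length $\omega_1$ on the natural numbers are determined, then there is an inner model of ZFC with a Woodin limit of Woodin cardinals.*

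The lower bound thus reaches the large cardinal in the Neeman–Woodin upper bound. We do not prove that our model is iterable.

**Outline and credits.** Section 2 uses the method of Kechris and Solovay [KS], which Woodin first applied to games of length $\omega_1$. It produces a model whose winning strategies survive the addition of a Cohen subset of $\omega_1$. Section 3 uses these strategies to show that a Martin-style cone filter behaves like a supercompactness measure on $\omega_1$. Section 4 proves a form of Woodinness for $\omega_3$, adapting Moschovakis's coding lemma and Woodin's strong normality argument [KW, §§3–5]. Sections 5–7 combine the two in a forcing that makes $\omega_1$ a Woodin limit of Woodin cardinals in an inner model. The forcing draws on supercompact Radin forcing [FW] and on Woodin's use of Prikry forcing to obtain infinitely many Woodin cardinals [KW].

**Conventions.** $\mathrm{OD}(v)$ means ordinal definable from the single parameter $v$. The class $H_v$ of hereditarily $\mathrm{OD}(v)$ sets is a model of ZFC with a canonical $\mathrm{OD}(v)$ wellorder. Filters are proper, and "a.e." refers to the filter at hand. For extenders and Woodin cardinals see [Ka, §26]. Beyond standard facts, we quote one result.

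**Theorem W (Woodin; see [KW]).** *Assume $\mathrm{ZF+DC+AD}$. For any set $X$, the supremum of the lengths of the $\mathrm{OD}(X)$ prewellorderings of $\mathbb R$ is a Woodin cardinal in $H_X$.*

## 2. Robust strategies

Let $\mathrm{ZFC}^-$ be ZFC without Power Set, formulated with Collection. The following definitions are made in $\mathrm{ZFC}^-$ together with "$\omega_1$ exists and $V=L[a]$ for some $a\subseteq\omega_1$." By condensation, $H(\theta)=L_\theta[a]$ for each uncountable cardinal $\theta$.

Let $\mathbb C=\omega^{<\omega_1}$, ordered by extension. We identify a generic filter with a sequence $c\in\omega^{\omega_1}$. This forcing is homogeneous, countably closed, of size $\omega_1$, and equivalent to its square.

A *description* is a triple $d=(\theta,\alpha,\varphi)$, where $\theta>\omega_1$ is a cardinal, $\alpha<\theta$, and $\varphi$ is a formula. Descriptions are ordered lexicographically. The game $G_d$ has length $\omega_1$, and I wins the run $r$ iff $H(\theta)\models\varphi(r,\alpha)$.

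A strategy is *robust* for $d$ if it is winning in $G_d$, and $\mathbb C$ forces that it wins the reinterpreted game $G_d$ against every sequence $y$ of opposing moves with $V[y]=V[c]$. Call $d$ *bad* if neither player has a robust strategy. Consider the statement

$$(\ast)\qquad V\text{ is a }\mathbb C\text{-generic extension of some }L[a]\text{ with }a\subseteq\omega_1^{L[a]},\text{ and no description is bad.}$$

**Theorem 3 ($\mathrm{ZFC}+(\ast)$).** *There is an OD set of ordinals $X$ such that $L[X]$ has a Woodin limit of Woodin cardinals.*

*Proof of Theorem 1 from Theorem 3.* Suppose that no $L[X]$ has a Woodin limit of Woodin cardinals. Let $\mathsf{Bad}$ be the theory $\mathrm{ZFC}^-$ + "$\mathbb C$ forces that some description is bad."

By homogeneity, the OD sets of ordinals of a $\mathbb C$-extension belong to the ground model. Theorem 3 therefore implies that $L[a]\models\mathsf{Bad}$ whenever $a\subseteq\omega_1^{L[a]}$. Then $L_\beta[a]\models\mathsf{Bad}$ for all large regular $\beta$.

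We define a game $G$. Each move is a pair of natural numbers, a *main* move and an *auxiliary* move. Given a run $r$, let $(\beta,\xi)$ be the lexicographically least pair with $\xi<\beta<\omega_1$ such that

$$M_r:=L_\beta[r{\restriction}\xi]\models\mathsf{Bad}+\text{“}\xi=\omega_1\text{.”}$$

Such a pair exists. Take the least $\xi_0\le\omega_1$ that is uncountable in $L[r{\restriction}\xi_0]$, so that $\xi_0=\omega_1^{L[r\restriction\xi_0]}$. Then collapse a countable elementary submodel of $(L_{\beta_0}[r{\restriction}\xi_0];\in,r{\restriction}\xi_0)$, where $\beta_0$ is large and regular.

Player I wins iff $M_r$ has a bad description and, for the least one $d$, it satisfies that the first $\xi$ main moves form a win for I in $G_d$. The winner is decided by $r{\restriction}\beta$, by a condition that is $\Delta^1_1$ on codes for countable sequences. So $G$ is open with payoff $\Pi^1_1$ in the codes. Let $\Sigma$ be a winning strategy for one of the players, and call the other player the opponent.

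Call a run $r$ *honest* if, in each block $[\omega\alpha,\omega\alpha+\omega)$, a fixed coordinate of the opponent's auxiliary moves spells out a real coding the countable set $\Sigma{\restriction}L_{\omega\alpha}[r{\restriction}\omega\alpha]$. Call a countable model $M=L_\beta[a]$, with $a\subseteq\xi=\omega_1^M$, *suitable* if

$$M\models\mathsf{Bad}\qquad\text{and}\qquad\Sigma{\restriction}\mathrm{HC}^M\in M.$$

If $r$ is honest then $M_r$ is suitable, because $\mathrm{HC}^{M_r}=L_\xi[r{\restriction}\xi]$. So suitable models exist. Fix one, $M=L_\beta[a]$, with $(\beta,\xi)$ lexicographically least.

Let $c$ be $\mathbb C^M$-generic over $M$, and put $W=M[c]$. Then $W$ has a least bad description $d$. Every $\mathbb C^M$-generic extension $W'$ of $W$ is also a $\mathbb C^M$-generic extension of $M$. By homogeneity, $W$ and $W'$ both satisfy $\mathsf{Bad}$, and $d$ is the least bad description of both.

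In $W$, define a strategy $\Sigma'$ for $G_d$ by simulating $\Sigma$. Use the opposing moves as the opponent's main moves. Supply auxiliary moves for the opponent that spell out $a$, $c$, and the $M$-least reals needed for honesty. Then play the main moves given by $\Sigma$. This can be done in $W$, since $\mathrm{HC}^W=\mathrm{HC}^M$ and $M$ is suitable.

Let $y$ be a sequence of opposing moves such that either $y\in W$, or $W[y]=W'$ for some $W'$ as above. The simulation produces a sequence $r$ of length $\xi$ with $L_\beta[r]=W$ or $L_\beta[r]=W'$, respectively. Extend it in $V$ to an honest run following $\Sigma$. By the minimality of $(\beta,\xi)$, this is the pair that decides the run. Since $\Sigma$ wins $G$, the strategy $\Sigma'$ defeats $y$ in $G_d$, as computed in $W$ or $W'$.

As $W$ is countable, it follows that $\Sigma'$ is robust for $d$ in $W$. This contradicts the choice of $d$. ∎

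The rest of the paper proves Theorem 3. From now on we assume $\mathrm{ZFC}+(\ast)$.

## 3. Determinacy and normal measures

Fix $A\subseteq\omega_1$ with $V=L[A]$, and note that GCH holds. Put $\mathbb H=H(\omega_2)$ and $\delta=\omega_3$. Strategies for games of length $\omega_1$ belong to $\mathbb H$. We code elements of $\mathbb H$ by members of $\omega^{\omega_1}$ in the usual absolute way, using wellfounded extensional relations. In all games, an object that is not of the prescribed form is replaced by a fixed default.

For $\omega_2\le\lambda<\delta$, let $K_\lambda$ be the least set that contains every ordinal below $\lambda$ and each of its own countable subsets. It is transitive, has size $\omega_2$, includes HC, and is closed under pairs and countable sequences. Put $K_{<\kappa}=\bigcup_{\lambda<\kappa}K_\lambda$ and $K=K_{<\delta}$.

There is a definable sequence of surjections $F_\lambda:\mathbb H\to K_\lambda$. If $A'\subseteq\omega_1$, $V=L[A']$ and $\beta<\omega_2$, let $F_\lambda(A',\beta)$ be the value at $\beta$ of the $L[A']$-least surjection $\omega_2\to K_\lambda$. On other arguments let $F_\lambda$ be $0$.

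If $c$ is $\mathbb C$-generic over $V$, then $V$ and $V[c]$ are both $\mathbb C$-extensions of the model $L[a]$ in $(\ast)$, and all three models have the same $K$. Hence

$$V\text{ and }V[c]\text{ satisfy the same formulas with parameters in }K\cup\mathrm{Ord}.\tag{1}$$

By $(\ast)$ and the reflection theorem, every game of length $\omega_1$ defined from ordinals has a robust strategy, where the definition of the game is reinterpreted in $V[c]$.

**Lemma 4.** *Every set of reals that is OD from an element of $K$ is determined.*

*Proof.* Otherwise there is an OD set $R\subseteq K_\lambda\times\omega^\omega$ with an undetermined section. Consider the following game of length $\omega_1$. Player I plays pairs, and his first coordinates code some $z\in\mathbb H$. In each block $[\omega\zeta,\omega\zeta+\omega)$, his second coordinates and II's moves form a real $x_\zeta$. He wins iff $R_{F_\lambda(z)}$ is undetermined and contains every $x_\zeta$.

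Player II has no winning strategy, since I can fix a suitable $z$ and defeat her induced strategy in each block. So I has a robust strategy $\Sigma$.

Let II play a generic $c$ against $\Sigma$. Some condition $p$, of limit length $\omega\zeta$, forces $F_\lambda(z)=b$ for a particular $b\in K_\lambda$. For each $y\in\omega^\omega$, the condition $p^\frown y$ determines $x_\zeta$ and forces that $R_b$ is undetermined and contains $x_\zeta$. By (1), these statements hold in $V$. But then the behaviour of $\Sigma$ in the block after $p$ is a winning strategy for I in $R_b$, a contradiction. ∎

**Lemma 5.** *There is a definable sequence $\langle\mu_\lambda:\omega_2\le\lambda<\delta\rangle$, where $\mu_\lambda$ is a countably complete fine filter on the countable subsets of $K_\lambda$, with the following property. For every OD relation $R$, almost every $\sigma$ satisfies*

$$\text{for all }\vec b\in\sigma:\qquad R(\vec b,\sigma)\iff R(\vec b,\sigma')\text{ for a.e. }\sigma'.\tag{2}$$

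*Moreover, $K_\lambda$ has at most $\omega_2$ OD subsets.*

*Proof.* Write $F=F_\lambda$, and let $\mathfrak A$ be the two-sorted structure $(\mathbb H,K_\lambda;\in,F)$. For $t\in\mathbb H$, let $\mathrm{Df}(t)$ be the set of elements definable in $\mathfrak A$ from $t$, and let $\sigma_t$ be its second sort. If $A\in\mathrm{Df}(t)$ then $\mathrm{Df}(t)\prec\mathfrak A$, since $A$ defines a wellorder of $\mathbb H$.

Let $\mu_\lambda$ be generated by the sets $\{\sigma_t:e\in\mathrm{Df}(t)\}$ for $e\in\mathbb H$. This filter is fine and countably complete. Each $\sigma_t$ is closed under pairs, so it suffices to prove (2) for a single variable $b$.

We define a game in which II tries to guess a truth value. Player I plays a code for a pair $(z,t)$. Player II plays two sequences $s,c\in\omega^{\omega_1}$, where $s$ is read as a code for a strategy for I.

Let $b(s,c)$ be the value of $F(z)$ that would result if I followed the strategy coded by $s$ against $(s,c)$. Let $\xi(s,c)$ be the least $\xi<\omega_1$ such that $b(s,c')=b(s,c)$ whenever $c'$ agrees with $c$ below $\xi$ and differs from $c$ in only countably many places. If there is no such $\xi$, put $\xi(s,c)=0$. The *guess* of II is "true" if $c(\xi(s,c))=0$, and "false" otherwise. All of this is definable in $\mathfrak A$. Player II wins the run $r$ iff her guess is the truth value of $R(F(z),\sigma_r)$.

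Suppose that I has a robust strategy $\Sigma$, coded by $s\in V$. Let $c$ be generic and work in $V[c]$. Every countable modification of $c$ is generic and generates $V[c]$. The value $b(s,c)$ lies in $K_\lambda\subseteq V$, so it is forced by an initial segment of $c$. Hence $\xi=\xi(s,c)$ is given by the first clause of its definition.

Change $c$ at $\xi$ alone to obtain $c'$, so that exactly one of $c(\xi)$ and $c'(\xi)$ is $0$. Then $b(s,c')=b(s,c)$ and $\xi(s,c')=\xi$, so the two guesses differ. Let $r$ and $r'$ be the runs of $\Sigma$ against $(s,c)$ and $(s,c')$. They are definable from each other, because $\Sigma$ and $\xi$ are definable from either one. Thus $\sigma_r=\sigma_{r'}$, and one of the two guesses is correct. This contradicts robustness.

So II has a winning strategy $\Sigma$. Put $e=(A,\Sigma)$. Given $z$ and $t$, let I play the $L[A]$-least code for $(z,(e,t))$ against $\Sigma$. The resulting run $r$ satisfies $\mathrm{Df}(r)=\mathrm{Df}(e,z,t)$. The formula $\psi$ that computes II's guess therefore satisfies

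$$\mathfrak A\models\psi(e,z,t)\iff R(F(z),\sigma_{(e,z,t)}).\tag{3}$$

For fixed $z$, this truth value is independent of $t$. Otherwise, by elementarity, there would be $t_0,t_1\in\mathrm{Df}(e,z)$ giving different values on the left. But both give the set $\sigma_{(e,z)}$ on the right.

Now suppose that $e\in\mathrm{Df}(t)$ and $b\in\sigma_t$. Choose $z\in\mathrm{Df}(t)$ with $F(z)=b$. By the previous paragraph, $R(b,\sigma_t)\iff R(b,\sigma_{t'})$ whenever $e,z\in\mathrm{Df}(t')$. This proves (2).

Finally, let $Z\subseteq K_\lambda$ be OD, and take $R(b,\sigma)$ to be "$b\in Z$." By (3), $Z$ is determined by some $e\in\mathbb H$, and $|\mathbb H|=\omega_2$. ∎

Two consequences of (2) will be used. Given an OD relation $R$ on $K_\lambda$, almost every $\sigma$ is closed under witnesses for $R$: apply (2) to "$\exists b'\in\sigma\,R(\vec b,b')$." Also, $\sigma\cap\omega_1$ is an ordinal for almost every $\sigma$: apply (2) to "$b\subseteq\sigma$."

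Fix a definable enumeration $\langle Z_i:i<\delta\rangle$, without repetitions, of the OD sets that are contained in some $K_\lambda$. We call $i$ the *index* of $Z_i$. Fix also a definable, strictly increasing function $\lambda\mapsto\lambda^*$ on $[\omega_2,\delta)$ such that $\lambda<\lambda^*<\delta$ and every OD subset of $K_\lambda$ has index below $\lambda^*$.

## 4. Reflection at $\omega_3$

In the following statement, all predicates are restricted to the universe of the structure.

**Proposition 6.** *Let $\vec B$ be a finite list of OD relations on $K$. There are arbitrarily large limit ordinals $\kappa<\delta$ with the following property. For each $\lambda\in[\kappa,\delta)$ there is an OD map $j$, taking OD subsets of $K_{<\kappa}$ to subsets of $K_\lambda$, such that whenever $b\in K_{<\kappa}$ and*

$$(K_\lambda;\in,\vec B,j(X_1),\dots,j(X_n))\models\varphi(b),$$

*there is $\bar\lambda\in[\omega_2,\kappa)$ with $b\in K_{\bar\lambda}$ and*

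$$(K_{\bar\lambda};\in,\vec B,X_1,\dots,X_n)\models\varphi(b).$$

It follows that $j(X)\cap K_{<\kappa}=X$, and that $j(B\cap K_{<\kappa})=B\cap K_\lambda$ for each $B$ in the list. It also follows that $\kappa$ is closed under any function $\delta\to\delta$ in the list.

### 4.1. Coding

In the games of this section, each player produces one element of $\mathbb H$ by playing a code for it. Call a function $\mathbb H\to\mathbb H$ *simple* if it is $\Sigma_1$-definable over $(\mathbb H,\in)$ from parameters. A player *wins simply* if some simple function gives a winning reply to every element produced by the other player. A winning strategy yields such a function: apply it to the $L[A]$-least code of the given element. So every OD game is won simply by one of the players.

Fix $k\ge1$ and a finite relational language extending $\{\in\}$, and consider expansions $\mathfrak N$ of $(\mathbb H,\in)$. A *code* is a pair $e=(\varphi,p)$, where $\varphi$ is a $\Sigma_k$ formula and $p\in\mathbb H$. Put

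$$W_e^{\mathfrak N}=\{w:\mathfrak N\models\varphi(e,w)\}.$$

The relation $w\in W_e^{\mathfrak N}$ is $\Sigma_k$, uniformly in $\mathfrak N$. Since $\varphi$ receives $e$ as an argument, a code may refer to itself.

Suppose we are given structures $\mathfrak N_i$ and sets $Y_i\subseteq\mathbb H$ for $i<\nu$, and structures $\mathfrak N'_l$ for $l<\nu'$. Call $e$ *sound* if $W_e^{\mathfrak N_i}\subseteq Y_i$ for all $i<\nu$. Let $|e|$ be the least $l$ with $W_e^{\mathfrak N'_l}=\emptyset$, or $\nu'$ if there is none. In the *coding game*, I plays a code $a$ and II plays a code $b$. Player II wins iff $a$ is unsound, or $b$ is sound and $|b|>|a|$.

**Lemma 7.** *Suppose that one of the players wins the coding game simply. Suppose that two fixed formulas of complexity below $k$, with a fixed parameter, define sets $P_i,Q_i$ in each $\mathfrak N_i$ and sets $P'_l,Q'_l$ in each $\mathfrak N'_l$, and that:*

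*(a) $Q_i\subseteq P_{i'}$ whenever $i<i'$;*

*(b) $Q'_l$ is nonempty, and is disjoint from $P'_{l'}\cup Q'_{l'}$ whenever $l'<l$;*

*(c) for each $l$ there is a sound $e$ with $W_e^{\mathfrak N'_l}\neq\emptyset$.*

*Then there is a sound $e$ with $|e|=\nu'$.*

*Proof.* Suppose I wins by the simple function $\Sigma$. Every $\Sigma(b)$ is sound. Choose $e$ with $W_e=\bigcup_bW_{\Sigma(b)}$ in all structures. Then $e$ is sound, and $|e|\ge|\Sigma(b)|\ge|b|$ for all sound $b$. If $|e|<\nu'$, taking a union with a code from (c) gives a sound $b$ with $|b|>|e|$. So $|e|=\nu'$.

Suppose II wins by $\Sigma$. Write $P,Q$ for the sets defined by the two formulas in an arbitrary structure. Let $e{\restriction}z$ be the canonical code for the set that equals $W_e$ if $z\notin P\cup Q$ and is empty otherwise. Choose $e$ such that, in all structures,

$$W_e=\bigcup_{z\in Q}W_{\Sigma(e\restriction z)}.$$

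We show by induction on $i$ that $W_e^{\mathfrak N_i}\subseteq Y_i$. Let $z\in Q_i$. The code $e{\restriction}z$ respects $Y_{i'}$ for $i'<i$ by induction, and it gives the empty set for $i'\ge i$ by (a). So it is sound, and hence so is $\Sigma(e{\restriction}z)$. This completes the induction.

Thus $e$ is sound, and so is every $e{\restriction}z$. Suppose $l=|e|<\nu'$, and take $z\in Q'_l$. By (b), $|e{\restriction}z|\ge l$, so $|\Sigma(e{\restriction}z)|>l$. Then $W_e^{\mathfrak N'_l}\ne\emptyset$, a contradiction. ∎

**Corollary 8.** *Let $\langle Q_i,Y_i:i<\nu\rangle$ be an OD sequence of nonempty subsets of $\mathbb H$, with the $Q_i$ pairwise disjoint. Then a single $\Sigma_1$ formula, with a single parameter, defines a nonempty subset of $Y_i$ over $(\mathbb H;\in,\bigcup_{i'<i}Q_{i'},Q_i)$ for every $i$.*

*Proof.* Apply Lemma 7, using these structures for both sequences. The coding game is OD. For (c), choose $z\in Q_l$ and $w\in Y_l$, and use the code that gives $\{w\}$ if $z\in Q$ and $\emptyset$ otherwise. ∎

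### 4.2. Levels and theories

Fix $\vec B$ and $\alpha_0\in[\omega_2,\delta)$. Add to $\vec B$ the relations "$b\in Z_i$" and "$b\in K_\lambda$", and the graph of $\lambda\mapsto\lambda^*$.

A *level* is an ordinal $\gamma\in[\alpha_0,\delta)$. A *statement* is a pair $(\varphi,z)$, where $\varphi$ is a formula and $z\in\mathbb H$. By recursion, let $\mathfrak M_\gamma$ be the structure $(\mathbb H,K_\gamma;\in,F_\gamma,\vec B)$ with two further predicates. For levels $\gamma'<\gamma$, these give the function $(\gamma',z)\mapsto F_{\gamma'}(z)$ and the relation $\mathfrak M_{\gamma'}\models\varphi(z)$.

A *theory* is an $\omega$-sequence of statements. If the theory $x$ holds at some level, let $\gamma(x)$ be the least such level. Levels of the form $\gamma(x)$ are called *new*. There are at most $\omega_2$ of them, $\alpha_0$ is new, and the successor of a new level is new. So their supremum $\kappa$ is a limit ordinal in $(\alpha_0,\delta)$. We shall show that $\kappa$ satisfies Proposition 6.

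Fix a level $\eta\ge\kappa$. Call a statement or theory *true* if it holds in $\mathfrak M_\eta$. Put

$$\Gamma=\{\gamma(x):x\text{ is a true theory}\},\qquad\Gamma_x=\{\gamma\in\Gamma:x\text{ holds at }\gamma\}.$$

For true $x$ we have $\gamma(x)\in\Gamma_x$. These sets therefore generate a filter on $\kappa$. A statement is true iff it holds at almost every $\gamma$.

In the next games, I and II produce theories $x$ and $y$, possibly along with other objects. The *truth rule* says that the owner of the first false statement in the list $x_0,y_0,x_1,y_1,\dots$ loses. Call a simple reply function $\Sigma$ *truthful* if the first false statement is never its own.

For truthful $\Sigma$ we define a true theory $\chi_\Sigma$. For each sequence of formulas $\varphi_0,\dots,\varphi_m$ such that place $m$ in the list belongs to $\Sigma$, it contains the following statement:

> For every opposing play, if the resulting list begins with $(\varphi_0,z_0),\dots,(\varphi_m,z_m)$, and $\varphi_n(z_n)$ holds for all $n<m$, then $\varphi_m(z_m)$ holds.

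By induction along the list we obtain:

$$\text{at any level where }\chi_\Sigma\text{ and the opposing theory hold, the theory played by }\Sigma\text{ holds.}\tag{4}$$

**Lemma 9.** *Let $f$ be an OD function with $f(\gamma)<\gamma$ for all levels $\gamma<\kappa$. Then there is $t\in\mathbb H$ such that $f(\gamma)=F_\gamma(t)$ for almost every $\gamma$.*

*Proof.* Suppose not.

*Step 1: if $F_\eta(t_0)=\alpha<\eta$, then $f(\gamma)\ne F_\gamma(t_0)$ for almost every $\gamma$.*

Let I play $(x,t)$ and II play $y$. Player I loses if $F_\eta(t)\neq\alpha$. Otherwise the truth rule applies. If both theories are true, I wins iff $f(\gamma)=F_\gamma(t)$ for $\gamma=\gamma(x\cup y)$. This game is OD.

Suppose I wins simply, by $\Sigma(y)=(x(y),t(y))$. Then $\Sigma$ is truthful, and the statement "$F(t(y))=F(t_0)$ for all $y$" is true. Let $\gamma\in\Gamma$ satisfy this statement and $\chi_\Sigma$. Write $\gamma=\gamma(y)$ with $y$ true. By (4), $x(y)$ is true and $\gamma(x(y)\cup y)=\gamma$. So $f(\gamma)=F_\gamma(t(y))=F_\gamma(t_0)$. This holds for almost every $\gamma$, contrary to our assumption.

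So II wins simply, by some $\Sigma$. The function $x\mapsto\Sigma(x,t_0)$ is truthful, and the same argument gives $f(\gamma)\ne F_\gamma(t_0)$ almost everywhere.

*Step 2: disjointness.* For $\alpha<\eta$, let $Y_\alpha$ consist of the pairs $(t,x)$ such that $F_\eta(t)=\alpha$, $x$ is a true theory, and $f(\gamma)\neq F_\gamma(t)$ for all $\gamma\in\Gamma_x$. These sets are nonempty by Step 1.

Apply Corollary 8 with $Q_\alpha=F_\eta^{-1}\{\alpha\}$. We obtain a formula and a parameter that define, over $\mathfrak M_\eta$, nonempty sets $C^\eta_\alpha\subseteq Y_\alpha$ for $\alpha<\eta$. Let $C^\gamma_\alpha$ be the sets that they define over $\mathfrak M_\gamma$.

There is a true theory $y_*$ saying that every member of every $C_\alpha$ is a pair $(t,x)$ such that $F(t)=\alpha$ and $x$ holds. It uses one statement for each formula that might occur in $x$. We claim that

$$C^\gamma_{f(\gamma)}\cap C^\eta_\alpha=\emptyset\qquad\text{for all }\gamma\in\Gamma_{y_*}\text{ and }\alpha<\eta.\tag{5}$$

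Indeed, if $(t,x)\in C^\gamma_{f(\gamma)}$, then $\gamma\in\Gamma_x$ and $F_\gamma(t)=f(\gamma)$. Hence $(t,x)\notin Y_\alpha$.

*Step 3: defining the earlier values of $f$.* Apply Corollary 8 along the new levels $\gamma$. Take $Q_\gamma=\{x:\gamma(x)=\gamma\}$, and take as target set the pairs $(t,\epsilon)$ such that $F_\gamma(t)=f(\gamma)$ and $\epsilon$ is the truth value of "$\gamma\in\Gamma$."

The sets $Q_\gamma$ and the functions $F_\gamma$, for $\gamma<\gamma'$, are uniformly definable over $\mathfrak M_{\gamma'}$. So $\Gamma\cap\gamma'$ and $f{\restriction}(\Gamma\cap\gamma')$ are definable over $\mathfrak M_{\gamma'}$, by formulas and a parameter that do not depend on $\gamma'$. It follows that, for any true theory $y$, the set

$$P_y^{\gamma'}=\bigcup\{C^\gamma_{f(\gamma)}:\gamma\in\Gamma_y\cap\gamma'\}$$

is definable over $\mathfrak M_{\gamma'}$, uniformly in $\gamma'$. The formula is fixed, and $y$ enters only as a parameter.

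*Step 4: a last coding game.* Regard each $(\mathfrak M_\gamma,\alpha)$, for $\alpha<\gamma$, as an expansion of $(\mathbb H,\in)$ by pulling back its second sort along $F_\gamma$. Fix $k$ above the complexity of the formulas that define $P^\gamma_y$ and $C^\gamma_\alpha$ there. For a true theory $y$, let $G(y)$ be the coding game with

$$\mathfrak N_\gamma=(\mathfrak M_\gamma,f(\gamma))\text{ and target set }\emptyset\quad(\gamma\in\Gamma_y),\qquad\qquad\mathfrak N'_\alpha=(\mathfrak M_\eta,\alpha)\quad(\alpha<\eta).$$

This game need not be OD, so consider the following OD game instead. Player I plays $(x,a)$ and II plays $(x',b)$. The truth rule applies first. If both theories are true, the winner is the winner of $(a,b)$ in $G(x\cup x')$.

One player wins this game simply, by a function $\Sigma$, which must be truthful. Put $y=y_*\cup\chi_\Sigma$, and let the other player always use the theory $y$. By (4), the theory $x$ played by $\Sigma$ is then true and satisfies $\Gamma_{x\cup y}=\Gamma_y$. So one of the players wins $G(y)$ simply.

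We apply Lemma 7 to $G(y)$, with $P=P^\gamma_y$ and $Q=C^\gamma_\alpha$ in $(\mathfrak M_\gamma,\alpha)$. Condition (a) is immediate. Condition (b) follows from (5) and the pairwise disjointness of the sets $C^\eta_\alpha$. For (c), take $z\in C^\eta_\alpha$ and a code that gives a nonempty set exactly when $z\in Q$. This code is sound by (5).

We obtain a sound $e$ such that $W_e^{(\mathfrak M_\eta,\alpha)}\ne\emptyset$ for all $\alpha<\eta$. This is a true statement about $e$, so it holds at some $\gamma\in\Gamma_y$. Taking $\alpha=f(\gamma)$ contradicts soundness. ∎

*Proof of Proposition 6.* Given $\lambda\ge\kappa$, take $\eta=\lambda^*+1$. Almost every $\gamma$ has the form $\bar\lambda^*+1$, for a unique $\bar\lambda$. For OD $X\subseteq K_{<\kappa}$, let $f_X(\gamma)$ be the index of $X\cap K_{\bar\lambda}$ for such $\gamma$, and $0$ for other $\gamma$.

By Lemma 9 there is $t_X$ with $f_X(\gamma)=F_\gamma(t_X)$ almost everywhere. Since statements holding almost everywhere are true, $F_\eta(t_X)$ is the index of a subset of $K_\lambda$, and it does not depend on the choice of $t_X$. Let $j(X)$ be this subset. The map $j$ is OD.

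Each $b\in K_{<\kappa}$ equals $F_{\gamma(x)}(z)$ for some $x$ and $z$. From $(x,z)$, a fixed formula defines $b$ at all levels above $\gamma(x)$, and defines nothing at other levels. So the first displayed assertion of Proposition 6, together with "$b\in K_\lambda$," is expressed by a true statement about $x,z,t_{X_1},\dots,t_{X_n}$. This statement holds at almost every $\gamma$, which gives the second displayed assertion. ∎

## 5. A forcing of Radin type

Put $\lambda_0=\omega_2$, and $\lambda_\theta=(\sup_{\theta'<\theta}\lambda_{\theta'})^*$ for $0<\theta<\delta$. Note that $\theta<\lambda_\theta$. Write $K^\theta=K_{\lambda_\theta}$.

The empty sequence is the only *stem* of rank $0$. For $\theta>0$, a stem of rank $\theta$ is a sequence $u\in K^\theta$ of triples whose first coordinates are strictly increasing nonzero ordinals, and which has a last entry $(\theta,\sigma_u,g_u)$. Let $S_\theta$ be the set of stems of rank $\theta$, and put $S_{<\theta}=\bigcup_{\theta'<\theta}S_{\theta'}$. Write $v\sqsubseteq u$ if $v$ is an initial segment of $u$. For a set $Z$ of stems, put $Z/v=\{u\in Z:v\sqsubseteq u\}$.

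If $v\sqsubseteq u$, then $v=u{\restriction}\mathrm{lh}(v)$ is $\mathrm{OD}(u)$, so $H_v\subseteq H_u$. For the same reason, every $\mathrm{OD}(v)$ set of stems extending $v$ has the form $Z/v$ with $Z$ OD.

By recursion on $\theta<\delta$ we shall define filters $U_\theta(v)$ on $S_\theta/v$, for $v\in S_{<\theta}$. The whole system will be definable. We write $Z\in U_\theta(v)$ to mean $(Z\cap S_\theta)/v\in U_\theta(v)$. We maintain two properties.

**(U1)** $U_\theta(v)$ is countably complete and measures every OD set, hence every $\mathrm{OD}(v)$ set.

**(U2)** If $Z$ is OD and $\operatorname{rank}(v)<\theta'<\theta$, then $Z\in U_\theta(v)$ iff $Z\in U_\theta(v')$ for $U_{\theta'}(v)$-a.e. $v'$.

### 5.1. The forcings

Let $0<\theta\le\delta$, and suppose the filters have been defined below $\theta$. Call $\Lambda\subseteq S_{<\theta}$ *$\theta$-large* if $\Lambda\in U_{\theta'}(v)$ whenever $v\in\Lambda$ and $\operatorname{rank}(v)<\theta'<\theta$. Large sets are closed under arbitrary unions and countable intersections.

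A *condition with stem $v$* is a $\theta$-large set $T$, with $v\in T\subseteq S_{<\theta}/v$, that is a countable intersection of $\mathrm{OD}(v)$ sets. Let $\mathbb P_\theta$ be the set of conditions, ordered by inclusion. If $u\in T$, then $T/u$ is a condition extending $T$. A countable intersection of conditions with the same stem is a condition.

**Lemma 10 (Prikry property).** *Let $D_0,D_1\subseteq\mathbb P_\theta$ be disjoint OD sets, closed under extension. Suppose that every condition outside $D_i$ has an extension in $D_{1-i}$, for $i=0,1$. Let $\Lambda_i$ be the set of stems of members of $D_i$. Then $\Lambda_0$ and $\Lambda_1$ are $\theta$-large and partition $S_{<\theta}$. Every condition contained in $\Lambda_i$ belongs to $D_i$.*

*Proof.* We have $\Lambda_i=\bigcup D_i$, so $\Lambda_i$ is large. The two sets are disjoint because conditions with the same stem are compatible. Consequently, if every extension of $T$ meets $\Lambda_i$, then $T$ has no extension in $D_{1-i}$, and so $T\in D_i$. This gives the last assertion.

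Let $\Lambda_2=S_{<\theta}\setminus(\Lambda_0\cup\Lambda_1)$. We claim that $\Lambda_2$ is large. Otherwise, by (U1), there are $v\in\Lambda_2$, $\theta'<\theta$ and $i<2$ with $\Lambda_i\in U_{\theta'}(v)$. Put

$$\Lambda=\Lambda_i\cup\{v'\in S_{<\theta'}:\Lambda_i\in U_{\theta'}(v')\}.$$

This OD set is large. To check this, let $v'$ lie in its second part, and let $\operatorname{rank}(v')<\theta''<\theta$. If $\theta''<\theta'$, use (U2). If $\theta''=\theta'$, use the definition. If $\theta''>\theta'$, use (U2) and the largeness of $\Lambda_i$.

Every condition contained in $\Lambda$ meets $\Lambda_i$. Hence $\Lambda/v\in D_i$, contradicting $v\in\Lambda_2$. This proves the claim.

If some $v$ belonged to $\Lambda_2$, then $\Lambda_2/v$ would be a condition with no extension in $D_0\cup D_1$. So $\Lambda_2$ is empty. ∎

### 5.2. The filters

Now let $\theta<\delta$. Every condition in $\mathbb P_\theta$ has the form $(S_{<\theta}\cap\bigcap_{i\in s}Z_i)/v$ for a countable $s\subseteq\lambda_\theta$. We call $(v,s)\in K^\theta$ a *label* for it. For countable $\sigma\subseteq K^\theta$, let $\mathbb P^\sigma$ be the set of conditions that have a label in $\sigma$.

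A sequence $T_0\supseteq T_1\supseteq\cdots$ in $\mathbb P^\sigma$ determines a stem

$$u=w^\frown\langle(\theta,\sigma,g)\rangle\in S_\theta.$$

Here $w$ is the union of the stems of the $T_n$, and $g$ is the set of labels in $\sigma$ of conditions that contain some $T_n$. We identify $g$ with the corresponding filter on $\mathbb P^\sigma$. The stem $u$ depends only on a tail of the sequence.

The descending sequences in the countable set $\mathbb P^\sigma$ form a Polish space. For $T\in\mathbb P_\theta$ and a set $Z$ of stems, define:

- $T\Vdash_\sigma Z$ iff $T\in\mathbb P^\sigma$ and comeager many sequences beginning with $T$ determine a stem in $Z$;
- $T\Vdash^*Z$ iff $T\Vdash_\sigma Z$ for $\mu_{\lambda_\theta}$-a.e. $\sigma$;
- $Z\in U_\theta(v)$ iff $T\Vdash^*Z$ for some $T$ with stem $v$.

Then $U_\theta(v)$ is a countably complete filter on $S_\theta/v$. This follows from the Baire category theorem, the countable completeness of $\mu_{\lambda_\theta}$, and the closure of conditions with stem $v$ under countable intersections.

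Let $Z\subseteq S_\theta$ be OD, and let $Z^c$ be its complement. Each relation $\Vdash_\sigma$ persists to extensions in $\mathbb P^\sigma$, so $\Vdash^*$ persists to extensions in $\mathbb P_\theta$.

Suppose $T\in\mathbb P^\sigma$ and $T\not\Vdash_\sigma Z$. The associated Banach–Mazur game is OD from an enumeration of $\sigma$, so it is determined by Lemma 4. The sequences giving a stem in $Z$ are therefore meager in some basic open set. Hence some $T'\subseteq T$ satisfies $T'\Vdash_\sigma Z^c$.

By (2), for almost every $\sigma$ the relations $\Vdash_\sigma$ and $\Vdash^*$ agree on $\mathbb P^\sigma$ about $Z$ and about $Z^c$. So whenever $T\not\Vdash^*Z$, some $T'\subseteq T$ satisfies $T'\Vdash^*Z^c$. The same holds with $Z$ and $Z^c$ exchanged.

Lemma 10 now applies. Writing

$$[Z]=\{v\in S_{<\theta}:Z\in U_\theta(v)\},$$

we find that $[Z]$ and $[Z^c]$ are $\theta$-large and partition $S_{<\theta}$. This gives (U1) and (U2) at $\theta$, and completes the recursion. Lemma 10 also shows that $T\subseteq[Z]$ implies $T\Vdash^*Z$.

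### 5.3. Typical stems

Say that $u\in S_\theta$ *obeys* $\Lambda\subseteq S_{<\theta}$ if some condition in $g_u$ is contained in $\Lambda$. Say that an OD set is *indexed in* $\sigma$ if its index belongs to $\sigma$.

**Lemma 11.** *Let $v\in S_{<\theta}$, where $\theta<\delta$. Fix a set $C\in\mu_{\lambda_\theta}$, an OD family $\langle D_b:b\in K^\theta\rangle$ of dense subsets of $\mathbb P_\theta$, and an OD sequence $\langle Y_i:i<\lambda_\theta\rangle$ of subsets of $S_\theta$. Then $U_\theta(v)$-almost every $u$ satisfies:*

*(a) $\sigma_u\in C$, and $g_u$ is a filter on $\mathbb P^{\sigma_u}$;*

*(b) $g_u$ meets $D_b$ for all $b\in\sigma_u$;*

*(c) if $i\in\sigma_u$ and $u$ obeys $[Y_i]$, then $u\in Y_i$.*

*Proof.* For almost every $\sigma\in C$, closure under witnesses makes $D_b\cap\mathbb P^\sigma$ dense in $\mathbb P^\sigma$ for all $b\in\sigma$. By (2), we may also assume that $T\Vdash_\sigma Y_i$ whenever $i\in\sigma$, $T\in\mathbb P^\sigma$ and $T\subseteq[Y_i]$. For such $\sigma$, the requirements exclude only countably many meager sets of descending sequences. ∎

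For $0<\theta\le\delta$, a *$\theta$-name* is an OD set $\tau\subseteq S_{<\theta}\times\omega_2$ such that, for each $\zeta$, both $\tau^\zeta=\{v:(v,\zeta)\in\tau\}$ and its complement in $S_{<\theta}$ are $\theta$-large. For any set $\tau$, write $\tau(v)=\{\zeta:(v,\zeta)\in\tau\}$. For a $\theta$-name $\tau$ and $u\in S_\theta$, put

$$\tau[u]=\{\zeta\in\sigma_u\cap\omega_2:u\text{ obeys }\tau^\zeta\}.$$

Note that $\tau(v)\in H_v$ and $\tau[u]\in H_u$.

**Lemma 12.** *Let $v\in S_{<\theta}$, where $\theta\le\delta$. Let $\rho<\omega_1$, and let $\tau$ be a $\theta$-name. The following are conditions in $\mathbb P_\theta$:*

$$\{u\in S_{<\theta}/v:\tau(u)\cap\rho=\tau(v)\cap\rho\},\qquad\{u\in S_{<\theta}/v:\mathcal P(\rho)\cap H_u=\mathcal P(\rho)\cap H_v\}.$$

*Proof.* The first set is a countable intersection of large sets.

For the second, it suffices to show that $\mathcal P(\rho)\cap H_u\subseteq H_{v'}$ for $U_{\theta'}(v')$-a.e. $u$, for all $v'$ and $\theta'$. Otherwise, for almost every $u$, let $Y(u)$ be the least subset of $\rho$ in $H_u\setminus H_{v'}$. By (U1), $Y(u)$ is almost everywhere equal to $\{\zeta<\rho:\zeta\in Y(u')\text{ for a.e. }u'\}$. This set is in $H_{v'}$, a contradiction. ∎

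The next lemma is what will make our extenders measure all subsets of their critical points.

**Lemma 13.** *Let $v\in S_{<\theta}$, where $\theta<\delta$. For $U_\theta(v)$-almost every $u$, every subset of $\sigma_u\cap\omega_2$ in $H_u$ equals $\tau[u]$ for some $\theta$-name $\tau$ indexed in $\sigma_u$.*

*Proof.* Let $Y(u)$ be the least counterexample in $H_u$, or $\emptyset$ if there is none. Put $Y_\zeta=\{u\in S_\theta:\zeta\in Y(u)\}$, and define a $\theta$-name by $\tau^\zeta=[Y_\zeta]$. Its index is below $\lambda_\theta$.

For each $\zeta$, the conditions contained in $[Y_\zeta]$ or in $[Y_\zeta^c]$ are dense. Apply Lemma 11 to these dense sets, to the sets $Y_\zeta$, and to their complements. For almost every $u$, the name $\tau$ is indexed in $\sigma_u$ and $Y(u)=\tau[u]$. Such a $u$ has no counterexample. ∎

## 6. Woodin cardinals and extenders over stems

Write $\Omega=\omega_1^V$.

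**Lemma 14.** *Let $v$ be a stem, let $\theta=\operatorname{rank}(v)+1$, and let $\rho<\Omega$. For $U_\theta(v)$-almost every $u$, the model $H_u$ has a Woodin cardinal in the interval $(\rho,\Omega)$.*

*Proof.* Let $\Theta$ be the supremum of the lengths of the $\mathrm{OD}(v)$ prewellorderings of $\mathbb R$. Then $\omega_1\le\Theta\le\omega_2$.

First we check that $\Theta$ is Woodin in $H_v$. Choose an $\mathrm{OD}(v)$ set $X\subseteq\mathrm{Ord}\times\mathbb R$ that codes a wellordered list of all $\mathrm{OD}(v)$ sets of reals, together with a set of ordinals coding $V_{\Theta+1}\cap H_v$. Every element of $L(X,\mathbb R)$ is OD from $v$ and a real. So this model satisfies AD by Lemma 4, and it inherits DC from $V$. Its $\mathrm{OD}(X)$ sets of reals are exactly the $\mathrm{OD}(v)$ sets of reals. Its $H_X$ has the same $V_{\Theta+1}$ as $H_v$. Now apply Theorem W.

Let $\mathcal Q$ be the two-sorted structure $(\Theta,\mathcal P(\Theta)\cap H_v)$, with order, Gödel pairing and membership. Its second sort consists of the sets $Z_i(v)\cap\Theta$ for $i<\lambda_\theta$. By closure under witnesses, for almost every $u$ we have

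$$\big(\sigma_u\cap\Theta,\ \{Z_i(v)\cap\Theta:i\in\sigma_u\cap\lambda_\theta\}\big)\prec\mathcal Q.$$

Let $(\gamma,\mathcal R)$ be the collapse of this substructure. We may assume $\rho+1\subseteq\sigma_u$, so $\rho<\gamma<\Omega$. Clearly $\mathcal R\subseteq H_u$.

The only condition in $\mathbb P_\theta$ with stem $v$ is $\{v\}$. So for almost every $u$ we have $\{v\}\in g_u$, and hence $\tau[u]=\tau(v)\cap\sigma_u$ for all $\theta$-names $\tau$. Lemma 13 now gives $\mathcal R=\mathcal P(\gamma)\cap H_u$.

In a model of ZFC, the Woodinness of an ordinal is expressed by a sentence about that ordinal and its power set, in the language of $\mathcal Q$. So $\gamma$ is Woodin in $H_u$. ∎

For sets of ordinals $\vec Y$, regard $L_\rho[\vec Y]$ as a structure with the predicates $Y_k\cap\rho$. Let $\xi<\Omega$, and let $\pi$ map a family of subsets of $\xi$ to subsets of $\Omega$. Call $\pi$ *reflecting* if, for all finite lists $\vec Y$ from its domain, all $\vec\zeta<\xi$ and all formulas $\psi$,

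$$\exists\rho<\Omega\ \ L_\rho[\pi(\vec Y)]\models\psi(\vec\zeta)\quad\Longrightarrow\quad\exists\rho<\xi\ \ L_\rho[\vec Y]\models\psi(\vec\zeta).$$

**Lemma 15.** *Let $\tau_*$ be a $\delta$-name, let $T_0\in\mathbb P_\delta$, and let $\rho_0<\Omega$. There are $\xi\in(\rho_0,\Omega)$ and a condition $T_1\subseteq T_0$, with stem $u$, such that every condition $T\subseteq T_1$ contains a stem $u'$ with the following property:*

$$H_{u'}\text{ contains a reflecting map with domain }\mathcal P(\xi)\cap H_u\text{ and with }\tau_*(u')\cap\Omega\text{ in its range.}\tag{6}$$

*Proof.* Let $v_0$ be the stem of $T_0$. Apply Proposition 6 to a list consisting of $\tau_*$, the function $\theta\mapsto\lambda_\theta$, and the relations "$b\in Z_i$," "$v\in S_\theta$" and "$Z_i\in U_\theta(v)$." This gives $\kappa>\operatorname{rank}(v_0)$ and maps $j_\lambda$. We use only $\lambda>\lambda_{\kappa+1}$.

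Since $\kappa$ is closed under $\theta\mapsto\lambda_\theta$, the stems in $K_{<\kappa}$ are exactly those of rank below $\kappa$. Thus $\tau_0=\tau_*\cap K_{<\kappa}$ is a $\kappa$-name, and $j_\lambda(\tau_0)=\tau_*\cap K_\lambda$.

*Step 1: the maps preserve largeness.* Let $\Lambda$ be OD and $\kappa$-large. Every $K_{\bar\lambda}$ with $\bar\lambda<\kappa$ satisfies the following sentence:

> For each stem $v\in\Lambda$, and each $\theta>\operatorname{rank}(v)$ such that $\lambda_{\theta+1}$ exists, there is $i$ with $Z_i\in U_\theta(v)$ and $Z_i\cap S_\theta\subseteq\Lambda$.

Indeed, one can take for $i$ the index of $\Lambda\cap S_\theta$. By Proposition 6, the sentence holds of $j_\lambda(\Lambda)$ in $K_\lambda$. So for every stem $v\in j_\lambda(\Lambda)$,

$$j_\lambda(\Lambda)\in U_\theta(v)\quad\text{whenever }\operatorname{rank}(v)<\theta\text{ and }\lambda_{\theta+1}<\lambda.\tag{7}$$

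Since $\Lambda\subseteq j_\lambda(\Lambda)$, this gives $\Lambda\subseteq[j_\lambda(\Lambda)\cap S_\kappa]$.

Let $Y^\lambda$ be the set of $u\in S_\kappa$ that belong to $j_\lambda(\Lambda)$ for every $\kappa$-large $\Lambda$ that is indexed in $\sigma_u$ and obeyed by $u$. By Lemma 11(c), $Y^\lambda\in U_\kappa(v_0)$. Each $Y^\lambda$ is OD, and $S_\kappa$ has fewer than $\delta$ OD subsets. So there is a set $Y$ with $Y^\lambda=Y$ for unboundedly many $\lambda<\delta$.

*Step 2: the choice of $u$.* Let $b$ be a tuple consisting of a formula $\psi$, countable ordinals $\vec\zeta$, and the indices of finitely many $\kappa$-names $\vec\tau$. Call $\rho<\Omega$ a *$b$-witness at $v$* if $L_\rho[\vec\tau(v)]\models\psi(\vec\zeta)$.

Let $\Lambda_b$ be the union of the conditions in $\mathbb P_\kappa$ none of whose members has a $b$-witness. This set is OD and $\kappa$-large. Let $D_b$ consist of the conditions $T\in\mathbb P_\kappa$ such that either

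- $T\subseteq\Lambda_b$, or
- the stem of $T$ has a least $b$-witness $\rho$, and each $\tau_k(v')\cap\rho$ is constant for $v'\in T$.

By Lemma 12, $D_b$ is dense.

By Lemmas 11 and 13 we can choose $u\in T_0\cap Y$ with the following properties, where $\sigma=\sigma_u$.

- The conclusion of Lemma 13 holds, and $g_u$ is a filter meeting $D_b$ for every such tuple $b\in\sigma$.
- The set $\xi=\sigma\cap\Omega$ is an ordinal above $\max(\rho_0,\omega)$, and $\tau_0$ is indexed in $\sigma$.
- The set $\sigma$ is closed under pairing and under the map taking $b$ to the index of $\Lambda_b$.
- The set $\sigma$ is closed under the map taking $b$ and a label $(v,s)$ to the least $b$-witness at $v$, when there is one.

*Step 3: for every $\theta\in(\kappa,\delta)$, property (6) holds for $U_\theta(u)$-almost every $u'$.*

Choose $\lambda>\lambda_{\theta+1}$ with $Y^\lambda=Y$, and write $j=j_\lambda$. By (7) and countable completeness, almost every $u'$ belongs to $j(\Lambda)$ for all $\kappa$-large $\Lambda$ that are indexed in $\sigma$ and obeyed by $u$. Fix such a $u'$. We claim that, for $\kappa$-names $\vec\tau$ indexed in $\sigma$ and for $\vec\zeta<\xi$,

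$$\exists\rho<\Omega\ \ L_\rho[j(\vec\tau)(u')]\models\psi(\vec\zeta)\quad\Longrightarrow\quad\exists\rho<\xi\ \ L_\rho[\vec\tau[u]]\models\psi(\vec\zeta).\tag{8}$$

Let $b\in\sigma$ be the corresponding tuple, and take $T\in g_u\cap D_b$.

Suppose first that $T\subseteq\Lambda_b$. Then $u'\in j(\Lambda_b)$. The assertion that no member of $\Lambda_b$ has a $b$-witness is first order over each $(K_{\bar\lambda};\in,\Lambda_b,\vec\tau)$, and it holds there. By Proposition 6, it holds of $j(\Lambda_b)$ and $j(\vec\tau)$ in $K_\lambda$. So the left side of (8) is false.

Otherwise the stem $v$ of $T$ has a least $b$-witness $\rho$. By the closure of $\sigma$, we have $\rho<\xi$. By constancy on $T$, we have $\tau_k[u]\cap\rho=\tau_k(v)\cap\rho$ for each $k$. So the right side of (8) is true. This proves the claim.

For $\kappa$-names $\tau$ indexed in $\sigma$, put

$$\pi(\tau[u]\cap\xi)=j(\tau)(u')\cap\Omega.$$

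This is well defined, by (8) applied to the sentence saying that two predicates differ. It is reflecting by (8), and its domain is $\mathcal P(\xi)\cap H_u$ by Lemma 13. The map $\pi$, its arguments and its values are all $\mathrm{OD}(u')$, since $j$ is OD and $u$ is $\mathrm{OD}(u')$. So $\pi\in H_{u'}$. Finally, $\pi(\tau_0[u]\cap\xi)=\tau_*(u')\cap\Omega$.

*Step 4: the condition.* Let $J$ be the $\mathrm{OD}(u)$ set of stems extending $u$ that satisfy (6). Put

$$T'=\{v\in S_{<\delta}/u:J\in U_\theta(v)\text{ for unboundedly many }\theta<\delta\}.$$

By Step 3, $u\in T'$. To see that $T'$ is $\delta$-large, let $v\in T'$ and $\theta'>\operatorname{rank}(v)$. By (U2), for unboundedly many $\theta$ the set $\{v'\in S_{\theta'}/v:J\in U_\theta(v')\}$ belongs to $U_{\theta'}(v)$. These are $\mathrm{OD}(v)$ subsets of $S_{\theta'}/v$, so there are fewer than $\delta$ of them. One of them therefore occurs for unboundedly many $\theta$, and that one is contained in $T'$.

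Put $T_1=T'\cap(T_0/u)$. If $T\subseteq T_1$ has stem $v$, then $T$ and $J$ both belong to some $U_\theta(v)$. So $T$ meets $J$. ∎

## 7. The model

Let $G\subseteq\mathbb P_\delta$ be generic over $V$. Let $N$ be the class of sets that are hereditarily ordinal definable in the structure $(V[G];\in,V,G)$. Then $N\models\mathrm{ZFC}$, and $N$ has a wellorder definable in that structure.

Suppose that $\varphi$ is a formula of the forcing language with OD names as parameters. The sets of conditions forcing $\varphi$ and forcing $\neg\varphi$ are OD in $V$, and they satisfy the hypotheses of Lemma 10.

**Lemma 16.** *In $N$, the ordinal $\Omega$ is a Woodin cardinal and a limit of Woodin cardinals.*

*Proof.* If $v$ is the stem of a member of $G$, then it is the only such stem of its length. Hence $H_v\subseteq N$.

*Bounded subsets of $\Omega$.* Let $X\subseteq\Omega$ belong to $N$. Its definition gives it an OD name $\dot X$ for a subset of $\Omega$. By Lemma 10,

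$$\tau_X=\{(v,\zeta):\text{some condition with stem }v\text{ forces }\zeta\in\dot X\}$$

is a $\delta$-name. By Lemmas 10 and 12, for each stem $v$ and each $\rho<\Omega$,

$$\text{some condition with stem }v\text{ forces }\dot X\cap\rho=\tau_X(v)\cap\rho.\tag{9}$$

By density, $X\cap\rho\in H_v$ for the stem $v$ of some member of $G$. Together with the second condition in Lemma 12, this shows that for each stem $u$ and each $\rho<\Omega$,

$$\text{some condition with stem }u\text{ forces }\mathcal P(\rho)\cap N=\mathcal P(\rho)\cap H_u.\tag{10}$$

By Lemma 14, (10) and density, $\Omega$ is a limit of Woodin cardinals of $N$.

*Reflecting maps in $N$.* Let $B\subseteq V_\Omega^N$ belong to $N$. In $N$, choose $X\subseteq\Omega$ that lists, in order, codes for the structures $(V_\alpha;\in,B\cap V_\alpha)$ with $\alpha<\Omega$. We can arrange that, for each inaccessible $\rho<\Omega$ of $N$, the set $X\cap\rho$ lists the codes for $\alpha<\rho$. Then $L_\rho[X]=V_\rho^N$ for such $\rho$.

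Apply Lemma 15 to $\tau_X$. Shrink the resulting condition using (10) at $u$ and $\xi$, and then use (9) at the stems $u'$. By density there are arbitrarily large $\xi<\Omega$ with the following property. For every $\rho<\Omega$, the model $N$ contains a reflecting map $\pi$ with domain $\mathcal P(\xi)\cap N$, and a set $Y_*\subseteq\xi$, such that

$$\pi(Y_*)\cap\rho=X\cap\rho.$$

*From reflecting maps to embeddings.* Work in $N$. Fix such a $\xi$, an inaccessible $\rho\in(\xi,\Omega)$, and corresponding $\pi$ and $Y_*$. Reflection implies that $\xi$ is closed under the Gödel coding of finite sequences. So $\pi$ also acts on relations on $\xi$ and on subsets of $[\xi]^{<\omega}$.

A counterexample to any of the following assertions would appear in some $L_{\rho'}[\pi(\vec Y)]$ with $\rho'<\Omega$, and would reflect to a contradiction below $\xi$.

- We have $\pi(Y)\cap\xi=Y$ for all $Y\subseteq\xi$. Also $\pi(\xi)=\Omega$, and $\pi(Y)=Y$ for bounded $Y\subseteq\xi$.
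- The map $\pi$ commutes with Boolean operations, with the addition of dummy coordinates, and with taking sections at ordinals below $\xi$. It preserves equality and order between coordinates.
- If $f:[\xi]^n\to\xi$ and $b\in\pi(\{x:f(x)<\max x\})$, then $(b,\beta)\in\pi(\operatorname{graph}f)$ for some $\beta<\max b$.

It follows that the sets

$$E_b=\{Y\subseteq[\xi]^{|b|}:b\in\pi(Y)\}\qquad(b\in[\rho]^{<\omega})$$

form a coherent, normal system of ultrafilters.

We check that this system is countably complete. Suppose $Y_n\in E_{b_n}$ for $n<\omega$. Enumerate $\bigcup_nb_n$ as $\langle\beta_m:m<\omega\rangle$. Let $p\subseteq\omega$ record the order relations among the $\beta_m$ and which of them make up each $b_n$. Put $Y=\{(n,x):x\in Y_n\}$.

The sequence $\langle\beta_m\rangle$ belongs to $V_\rho=L_\rho[\pi(Y_*)]$. So $L_\rho[\pi(Y_*),\pi(Y),p]$ contains a sequence of ordinals with pattern $p$ whose $n$th block lies in the $n$th section of $\pi(Y)$, for all $n$. Reflecting this statement gives an order-preserving map $h:\bigcup_nb_n\to\xi$ with $h[b_n]\in Y_n$ for all $n$, as required.

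The ultrapower $i:N\to N'$ by this system is therefore wellfounded. By normality, $i(Y)\cap\rho=\pi(Y)\cap\rho$ for all $Y\subseteq\xi$. Hence $\operatorname{crit}(i)=\xi$ and $i(\xi)\ge\rho$. Since $Y_*=\pi(Y_*)\cap\xi=X\cap\xi$, we get $i(X)\cap\rho=X\cap\rho$. By the choice of $X$,

$$V_\rho\subseteq N'\qquad\text{and}\qquad i(B)\cap V_\rho=B\cap V_\rho.$$

Thus, for every $B\subseteq V_\Omega$, there are arbitrarily large $\xi<\Omega$ that are $\rho$-strong for $B$ for all $\rho<\Omega$.

This also shows that $\Omega$ is regular. Suppose $B$ is a function $\gamma\to\Omega$ with $\gamma<\Omega$, and take such a $\xi>\gamma$. For $\alpha<\gamma$, choose $\rho>B(\alpha)$. Then $i(B(\alpha))=B(\alpha)<i(\xi)$, so $B(\alpha)<\xi$. Hence $B$ is bounded.

So $\Omega$ is inaccessible, and it is Woodin. ∎

*Proof of Theorem 3.* It remains to replace $N$ by an inner model of $V$. Call an OD $\mathbb P_\delta$-name a *term* if every condition forces it to belong to $N$. For terms $\vec x$, say that $\varphi(\vec x)$ is *accepted* if some condition with empty stem forces $N\models\varphi(\vec x)$.

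By Lemma 10, exactly one of $\varphi(\vec x)$ and $\neg\varphi(\vec x)$ is accepted. Accepted formulas are closed under conjunction and logical consequence. An accepted existential formula has a term as a witness, namely the canonical name for the least witness in the definable wellorder of $N$.

Let $N_\infty$ be the class of terms modulo accepted equality, with accepted membership. By induction on formulas, it satisfies exactly the accepted formulas. By Lemma 16, it satisfies ZFC and has a Woodin limit of Woodin cardinals.

The structure $N_\infty$ is set-like, because each member of a term $\dot x$ is equivalent to a canonical name whose rank is bounded in terms of $\dot x$.

It is also wellfounded. Suppose that "$\dot x_{n+1}\in\dot x_n$" were accepted for every $n$. The intersection of the countably many witnessing conditions is a condition with empty stem. It would force an infinite descending $\in$-chain, which is impossible.

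So $N_\infty$ collapses to an inner model of ZFC. Every term is OD, so this model is contained in HOD. In it, let $X$ be a set of ordinals coding $V_\gamma$, where $\gamma$ is a Woodin limit of Woodin cardinals. Then $X$ is OD. The model $L[X]$ has the same $V_\gamma$, which contains all the witnessing extenders. Hence $\gamma$ is a Woodin limit of Woodin cardinals in $L[X]$. ∎

This completes the proof of Theorem 1. Corollary 2 follows, since the games in Theorem 1 are ordinal definable.

## References

[AM1] J. P. Aguilera and S. Müller, *The consistency strength of long projective determinacy*, J. Symb. Log. 85 (2020), 338–366.

[AM2] J. P. Aguilera and S. Müller, *Projective games on the reals*, Notre Dame J. Form. Log. 61 (2020), 573–589.

[FW] M. Foreman and W. H. Woodin, *The generalized continuum hypothesis can fail everywhere*, Ann. of Math. 133 (1991), 1–35.

[GM] T. Gappo and S. Müller, *Long games just beyond fixed countable length*, arXiv:2601.03749 (2026).

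[Ka] A. Kanamori, *The Higher Infinite*, 2nd ed., Springer, 2003.

[KS] A. S. Kechris and R. M. Solovay, *On the relative consistency strength of determinacy hypotheses*, Trans. Amer. Math. Soc. 290 (1985), 179–211.

[KW] P. Koellner and W. H. Woodin, *Large cardinals from determinacy*, in Handbook of Set Theory, Springer, 2010.

[Mü] S. Müller, *Determinacy axioms and large cardinals*, arXiv:2302.02248 (2023).

[N1] I. Neeman, *The Determinacy of Long Games*, de Gruyter, 2004.

[N2] I. Neeman, *Games of length $\omega_1$*, J. Math. Log. 7 (2007), 83–124.

[Tr] N. Trang, *Generalized Solovay Measures, the HOD Analysis, and the Core Model Induction*, Ph.D. thesis, University of California, Berkeley, 2013.
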